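\documentclass{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist{nosep}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand\RR{\mathbb{R}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\Aa{\mathbb{A}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cD{\mathcal{D}}
\newcommand\an{\mathrm{an}}
\newcommand\trop{\mathrm{trop}}
\newcommand\id{\mathrm{id}}
\newcommand\eps{\varepsilon}
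\newcommand\binf{\boldsymbol{\infty}}
\newcommand\Lau[1]{{#1}(\!(t^{\RR})\!)}

\title{The homotopy type of an analytification via a single tropicalization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Berkovich analytification of a quasi-projective variety over any complete non-archimedean field maps to one of its tropicalizations by a homotopy equivalence. The variety may be singular, the valuation may be trivial, and the embedding can be chosen to work simultaneously for finitely many definable subsets. In particular, Payne's inverse system of tropicalizations of an affine variety has a cofinal subsystem of homotopy equivalences. We then treat the analytifications that retain residue field information. Over a real closed field a single tropicalization is a shape equivalence. If the field is separable it is a homotopy equivalence, and the real analytification of a semi-algebraic set is homeomorphic to a real semi-algebraic set. For every other residue field allowed by Cubides Kovacsics, Vicar\'ia and Ye, including the $p$-adic ones, the model-theoretic analytification is totally disconnected.
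\end{abstract}

\section{Introduction}\label{sec:intro}

An affine variety $X$ over a non-archimedean field $(K,v)$ has one analytification and many tropicalizations. Each finite sequence $\cF=(f_1,\dots,f_\ell)$ of regular functions gives a map
\[
\trop_\cF\colon X^\an\longrightarrow(\RR\cup\{\infty\})^\ell,\qquad x\longmapsto\bigl(v(f_1(x)),\dots,v(f_\ell(x))\bigr),
\]
with polyhedral image, and Payne \cite{Payne} showed that $X^\an$ is the inverse limit of these images. His theorem was extended to subschemes of toric varieties by Foster, Gross and Payne \cite{FGP}, and to the real analytification by Jell, Scheiderer and Yu \cite{JSY}. Cubides Kovacsics, Vicar\'ia and Ye \cite{CVY} recently proved it for spaces of hyperfield points and for their model-theoretic analytifications $\widehat X_T$.

A limit theorem says little about any individual term. Hrushovski and Loeser \cite{HL} proved, following Berkovich \cite{Berkovich}, that $X^\an$ deformation retracts onto a polyhedral skeleton. As Foster, Gross and Payne observe in their introduction, skeleta form inverse systems of deformation retractions, a property that the more elementary system of tropicalizations lacks. Indeed, a new coordinate can create new topology. For the affine line over $\CC(\!(t)\!)$, the sequence $(x-2,\,x^2(x-1))$ gives a tree, and appending $x(x-1)^2$ produces a loop. The closest earlier comparisons are the faithful tropicalization theorems of Baker, Payne and Rabinoff \cite{BPR} and of Gubler, Rabinoff and Werner \cite{GRW}, and the finiteness theorem of \cite{DHLY}. They embed a skeleton in a tropicalization, but do not control the rest of that tropicalization. To our knowledge it was not known whether a general variety has any tropicalization to which $X^\an$ maps by a homotopy equivalence.

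Our main result is that it always does. \emph{Over every complete non-archimedean field, every finite sequence of regular functions on $X$ extends to a finite sequence $\cF$ of generators of $K[X]$ such that}
\[
\trop_\cF\colon X^\an\longrightarrow\trop_\cF(X^\an)
\]
\emph{is a homotopy equivalence} (Corollary~\ref{cor:affine}). There is no hypothesis on the singularities, the characteristic or the residue field, and the valuation may be trivial. The same $\cF$ can be made to work for finitely many definable subsets. The corresponding statements hold for projective and quasi-projective varieties (Theorem~\ref{thm:main}, Corollary~\ref{cor:qp}). By the example above, the property need not pass to larger sequences. The theorem also strengthens faithful tropicalization on the topological side: a Hrushovski--Loeser skeleton embeds in a tropicalization as a deformation retract (Corollary~\ref{cor:skeleton}).

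The proof starts from the retraction of \cite{HL}, whose coordinates are definable functions with possibly infinite values. We first collapse the skeleton along contractible sets so that its coordinates become finite (Proposition~\ref{prop:collapse}). Next we write these coordinates as differences of minima of valuations of regular functions (Lemma~\ref{lem:dc}). Finally we replace each minimum by finitely many polynomials (Proposition~\ref{prop:forms}). The last two steps force us to record information that the skeleton does not see. We arrange for it to enter one function at a time, with connected range on each fibre of the preceding data, so that it never changes the homotopy type. The orthogonality of the value group and the residue field is what makes this possible in the last step. We obtain no bound on the number or the degrees of the functions.

The second half of the paper concerns the other spaces of \cite{CVY}. Over a real closed field, a valued form of Thom's lemma gives tropicalization maps that are shape equivalences over every semi-algebraic subset of their image, and homotopy equivalences if the field is separable (Theorem~\ref{thm:real}). This is a real counterpart of the Hrushovski--Loeser theorem, in which the polyhedron is a quotient instead of a subspace. Over a separable field we also determine the homeomorphism type: the real analytification of a semi-algebraic set is the real realization of any of its triangulations (Theorem~\ref{thm:polyhedron}). This corrects an assertion about paths in \cite{JSY}; see Remark~\ref{rmk:paths}. For a residue field that is neither algebraically closed nor real closed, $\widehat X_T(K)$ is totally disconnected (Theorem~\ref{thm:other}).

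Section~\ref{sec:prelim} fixes notation and gives a fibrewise criterion for homotopy equivalence. Section~\ref{sec:coordinates} constructs finite coordinates on a skeleton, and Section~\ref{sec:berkovich} proves the main theorem. Sections~\ref{sec:real} and~\ref{sec:other} treat real closed residue fields and the remaining ones.

\section{Preliminaries}\label{sec:prelim}

\subsection{Semilinear sets and definable maps}

Until Section~\ref{sec:real}, the field $K$ is complete for a possibly trivial valuation $v\colon K\to\RR_\infty=\RR\cup\{\infty\}$, with valuation ring $\cO$ and residue field $k$. Varieties are reduced, but need not be irreducible. Put $\Lambda=\QQ\cdot v(K^\times)$. If $\Lambda\neq0$ we rescale $v$ so that $1\in\Lambda$ and set $\eps=1$. If $\Lambda=0$ we set $\eps=0$. We write $\|\cdot\|$ for the supremum norm.

A \emph{$\Lambda$-affine} function is an affine function with rational slopes and constant term in $\Lambda$. A subset of $\RR_\infty^m$ is \emph{$\Lambda$-semilinear} if, for each choice of infinite coordinates, it is given by a Boolean combination of $\Lambda$-affine inequalities in the other coordinates. We say \emph{semilinear} when all real constants are allowed, and we apply both terms to maps through their graphs. Both classes are closed under first-order constructions. A real-valued $\Lambda$-semilinear function $\mu$ on a subset of $\RR^q$ has finitely many $\Lambda$-affine pieces, so there is a constant $C$ with
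\begin{equation}\label{eq:growth}
|\mu(c)|\leq C(\eps+\|c\|)\qquad\text{for all }c.
\end{equation}
The homeomorphism $y\mapsto e^{-y}$ from $\RR_\infty$ to $[0,\infty)$ makes semilinear sets and maps semi-algebraic.

A map $X^\an\to\RR_\infty^m$ is \emph{definable} if on each affine open subset it is the composite of some $\trop_\cF$ with a $\Lambda$-semilinear map. By quantifier elimination, these are the maps induced by the $K$-definable functions of $\mathrm{ACVF}$. A \emph{definable subset} of $X^\an$ is the preimage of a semilinear set under a definable map. Recall that $\trop_\cF$ is proper when $\cF$ generates $K[X]$. We use two standard consequences of quantifier elimination; see \cite[Chapter~2]{HL}.

\begin{fact}\label{fact:acvf}
Let $L$ be an algebraically closed valued extension of $K$ with value group $\RR$ and residue field $k_L$.
\begin{enumerate}
\item The image of a definable map on $X^\an$ is $\Lambda$-semilinear and equals the image of $X(L)$. Hence the image of a definable subset is semilinear.
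\item \textup{(Orthogonality)} A subset of $\RR_\infty^m\times\PP^q(k_L)$ that is definable in the valued field $L$ is a finite union of products of definable subsets of the two factors.
\end{enumerate}
\end{fact}

We need the theorem of Hrushovski and Loeser in the following form.

\begin{fact}[{\cite[Theorem~11.1.1 and Sections~14.1--14.2]{HL}}]\label{fact:HL}
Let $X$ be a quasi-projective variety over $K$ and let $\xi$ be a definable map on $X^\an$. There are a continuous definable map $\eta\colon X^\an\to[0,\infty]^w$ with image $\Sigma$, a continuous section $\sigma\colon\Sigma\to X^\an$ of $\eta$, and a homotopy from the identity to $\sigma\eta$ along whose tracks $\eta$ and $\xi$ are constant.
\end{fact}

Here $\eta$ is the retraction followed by coordinates on the skeleton, each split into its positive and negative parts. The constancy of $\xi$ and $\eta$ is given by clauses (1) and (4) of the cited theorem.

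One adjustment is needed if $K$ is not algebraically closed. The Galois group then acts on the finite index set $w$ through a finite group $G$, and the skeleton of $X^\an$ lies in $[0,\infty]^w/G$. This compact quotient is embedded in a larger cube by the continuous invariant functions
\[
\iota_a(y)=\min_{g\in G}\ \sum_{i:\,a_i>0}a_iy_{g(i)},\qquad a\in\{0,\dots,|w|\}^w .
\]
To see this, suppose that they agree at $y$ and $y'$. Those with $a\in\{0,1\}^w$ determine the sum of the $j$ smallest coordinates for each $j$, so $y'$ is a rearrangement of $y$. Choose $a$ such that $a_i=0$ exactly when $y_i=\infty$, and $a_i>a_j$ exactly when $y_i<y_j$. Among the rearrangements of $y$, the corresponding sum is minimal only at $y$. So $\iota_a(y')=\iota_a(y)$ forces $y\in Gy'$.

In Fact~\ref{fact:HL}, the map $\eta^{-1}(P)\to P$ is a homotopy equivalence for every subset $P\subseteq\Sigma$. In particular the fibres of $\eta$ are connected. If $\xi$ is continuous, then it factors through $\eta$ by the continuous semilinear map $\xi\sigma$.

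\subsection{A fibrewise criterion}

The next lemma is a relative semi-algebraic form of the Vietoris--Smale theorem. A subscript denotes the preimage of a point or subset of $C$.

\begin{lemma}\label{lem:fibrewise}
Let $A\xrightarrow{f}B\to C$ be continuous semi-algebraic maps of compact real semi-algebraic sets. If $A_c\to B_c$ is a homotopy equivalence for every $c\in C$, then $A_P\to B_P$ is a homotopy equivalence for every semi-algebraic $P\subseteq C$. In particular, taking $C=B$, the map $f$ is a homotopy equivalence if all its fibres are contractible.
\end{lemma}

\begin{proof}
Fix $c\in P$, and let $d$ be the pullback to $A$ of the distance to $c$. Triangulate $A$ compatibly with $A_P$ so that $d$ is affine on each simplex \cite[Theorem~4.5]{Coste}. Let $r$ be smaller than every positive value of $d$ at a vertex. A point with $d<r$ has a positive barycentric coordinate at some vertex where $d=0$. Shrinking its coordinates at the vertices where $d>0$, and renormalizing, deformation retracts $A_P\cap\{d<r\}$ onto $A_c$. The same argument applies to $B$.

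Thus $A_N\to B_N$ is a homotopy equivalence for every sufficiently small open ball $N$ of $P$ centred at $c$. As $c$ varies, these sets $B_N$ form an open cover of $B_P$ in which the intersection of two members is a union of members. By \cite[Theorem~6]{McCord}, a map that is a weak equivalence over each member of such a cover is a weak equivalence. Semi-algebraic sets have the homotopy type of finite complexes, so Whitehead's theorem applies.
\end{proof}

\begin{lemma}\label{lem:one-more}
Let $\Psi\colon X^\an\to\RR_\infty^m$ and $\gamma\colon X^\an\to\RR_\infty$ be continuous and definable, and let $Y\subseteq X^\an$ be compact and definable. Suppose that $\gamma$ maps each fibre of $\Psi|_Y$ onto an interval. If $Y\to\Psi(Y)$ is a homotopy equivalence, then so is $Y\to(\Psi,\gamma)(Y)$.
\end{lemma}

\begin{proof}
The fibres of the projection $(\Psi,\gamma)(Y)\to\Psi(Y)$ are nonempty compact intervals. It is therefore a homotopy equivalence by Lemma~\ref{lem:fibrewise}.
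\end{proof}

\section{Finite coordinates on a skeleton}\label{sec:coordinates}

In this section we replace the map $\eta$ of Fact~\ref{fact:HL} by a map with contractible fibres whose coordinates are given by global formulas in regular functions.

\subsection{Collapsing the points at infinity}

Write $\binf=(\infty,\dots,\infty)$. A set $W\subseteq[0,\infty]^p$ is \emph{upward closed} if it is stable under increasing coordinates.

\begin{lemma}\label{lem:corner}
Let $S\subseteq\RR^q\times[0,\infty]^p$ be closed and $\Lambda$-semilinear. There is a constant $C$ with the following property. For every $c\in\RR^q$ and every compact, upward closed, semilinear set $W\subseteq\bigl(C(\eps+\|c\|),\infty\bigr]^p$, the set $(S_c\cap W)\cup\{\binf\}$ is contractible.
\end{lemma}

Since $S_c\cap W$ is closed, it is then empty if $\binf\notin S_c$. If $\binf\in S_c$ and $W\neq\emptyset$, it is contractible.

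\begin{proof}
The statement holds for the empty set. If it holds for $S$, $S'$ and $S\cap S'$, then it holds for $S\cup S'$, because a union of two contractible compact polyhedra along a contractible subpolyhedron is contractible.

We argue by induction on $\dim S$. Partition $S$ into relatively open convex $\Lambda$-semilinear polyhedra $P_i$, each with a fixed set of infinite coordinates. Then $S=\bigcup_i\overline{P_i}$. For $i\neq j$, the set $\overline{P_i}\cap\overline{P_j}$ lies in $(\overline{P_i}\setminus P_i)\cup(\overline{P_j}\setminus P_j)$, which has dimension less than $\dim S$. So it suffices to treat $S=\overline P$, where $P$ is a closed convex polyhedron in $\RR^q\times[0,\infty)^J$ and the coordinates outside $J$ are infinite. The case $J=\emptyset$ is trivial.

Suppose first that the recession cone of $P$ contains a vector $(0,u)$ with $u_j>0$ for all $j\in J$. For $s\geq0$, translation by $su$ maps $P$ into itself, hence also $\overline P$, and it preserves $W$. Letting $s$ run through $[0,\infty]$ contracts $(S_c\cap W)\cup\{\binf\}$ to $\binf$.

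Otherwise $\mu(c)=\sup_{z\in P_c}\min_{j\in J}z_j$ is finite whenever $P_c\neq\emptyset$, since an unbounded linear program has a recession direction that increases its objective. By \eqref{eq:growth}, there is $C$ such that $\min_{j\in J}z_j\leq C(\eps+\|c\|)$ on $P$. This inequality passes to $\overline P$, so $S_c\cap W$ is empty.
\end{proof}

\begin{proposition}\label{prop:collapse}
Let $\Sigma\subseteq\RR^r\times[0,\infty]^w$ be closed and $\Lambda$-semilinear, with coordinates $(t,y)$. There is a continuous $\Lambda$-semilinear map $\beta\colon\Sigma\to\RR^m$ such that:
\begin{enumerate}
\item every nonempty fibre of $(t,\beta)$ on which $\eps+\|t\|>0$ is contractible;
\item $\beta$ is bounded if $\Lambda\neq0$, and vanishes on $\{t=0\}$ if $\Lambda=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each $I\subseteq w$, apply Lemma~\ref{lem:corner} to the part of $\Sigma$ on which $y_I=(y_i)_{i\in I}$ is finite, with parameter $c=(t,y_I)$. Let $C\geq1$ work for all $I$, and fix an integer $M>2C$. Choose a finite set $\mathcal A_I$ of $\Lambda$-affine functions of $(t,y_I)$ whose signs decide whether $(t,y_I,\binf)\in\Sigma$. Include in it the differences $y_i-y_j$ for $i,j\in I$. With the convention $\max\emptyset=0$, put
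\[
\theta=\eps+\|t\|,\qquad \delta_I=\max\bigl(0,\ M^{|I|}\theta-\max_{i\in I}y_i\bigr).
\]
If $\Lambda\neq0$, replace $\delta_I$ by $\min(\delta_I,1)$. For $\lambda\in\mathcal A_I$ put
\[
\lambda^I=\max\bigl(-\delta_I,\min(\lambda,\delta_I)\bigr),
\]
with value $0$ wherever $\delta_I=0$. This function is continuous on $\RR^r\times[0,\infty]^w$, because $y_I$ is finite where $\delta_I>0$ and $|\lambda^I|\leq\delta_I$. Let $\beta$ list all the $\delta_I$ and $\lambda^I$. Then (2) holds.

Let $B$ be a nonempty fibre of $(t,\beta)$ in the ambient space $\RR^r\times[0,\infty]^w$, with $\theta>0$. We have $\delta_\emptyset>0$, and at every point
\begin{equation}\label{eq:union}
\delta_I>0\text{ and }\delta_J>0\quad\Longrightarrow\quad\delta_{I\cup J}>0.
\end{equation}
So there is a largest $I$ with $\delta_I>0$ on $B$. We split the equations of $B$ into two groups.

The equations indexed by subsets $J\subseteq I$ involve only $y_I$. They define a compact set $A\subseteq[0,M^{|I|}\theta)^I$. Since $\delta_I>0$, each $\lambda\in\mathcal A_I$ has the sign of $\lambda^I$, which is constant on $A$. On the convex cell defined by these signs the order of the coordinates $y_i$ is fixed, so each $\max_{j\in J}y_j$ is linear. There, prescribing the value of $\delta_J$ confines an affine function to an interval, and so does prescribing $\lambda^J$ once $\delta_J$ is fixed. Hence $A$ is convex.

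The remaining equations say that $\delta_J=0$ for $J\not\subseteq I$. When $y_I\in A$, it suffices by \eqref{eq:union} to impose them for $J\supsetneq I$. They then read
\[
\max_{j\in J\setminus I}y_j\geq M^{|J|}\theta\qquad(J\supsetneq I).
\]
These conditions define a nonempty, compact, upward closed set $W\subseteq[M^{|I|+1}\theta,\infty]^{w\setminus I}$. Thus $B=\{t\}\times A\times W$.

For $y_I\in A$ we have $C(\eps+\|(t,y_I)\|)\leq2CM^{|I|}\theta<M^{|I|+1}\theta$. By Lemma~\ref{lem:corner}, the fibre of $\Sigma\cap B\to A$ over $y_I$ is contractible if $(t,y_I,\binf)\in\Sigma$, and empty otherwise. By the choice of $\mathcal A_I$, the same alternative holds throughout $A$. So $\Sigma\cap B$ is empty or, by Lemma~\ref{lem:fibrewise}, homotopy equivalent to the convex set $A$.
\end{proof}

\subsection{Global formulas}

For an affine variety $U$, let $\cP(U)$ be the set of functions $\frac1N\min_jv(g_j)$ on $U^\an$, where $N\geq1$ is an integer and the $g_j\in K[U]$ are finitely many functions without common zero. This set contains $\Lambda$ and is closed under sums, minima and positive rational multiples. Hence
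\[
\cD(U)=\{p-q: p,q\in\cP(U)\}
\]
is a $\QQ$-vector space closed under minima and maxima.

The last part of the next proof uses McShane's extension formula \cite{McShane}. The link between the Lipschitz property and formulas in minima and maxima also appears in \cite{DHLY}.

\begin{lemma}\label{lem:dc}
Let $b\colon U^\an\to\RR$ be continuous and definable, and bounded if $\Lambda\neq0$. Then $b\in\cD(U)$.
\end{lemma}

\begin{proof}
Write $b=\beta\circ\trop_\cF$, where $\cF=(f_1,\dots,f_\ell)$ generates $K[U]$. By properness, $T=\trop_\cF(U^\an)$ is closed and $\beta$ is continuous on $T$. Put $\theta(y)=\max(\eps,-y_1,\dots,-y_\ell)$. The sets $T_s=T\cap\{\theta\leq s\}$ are compact.

We first truncate the coordinates. For $s\geq\eps$ and $m\geq0$, let $\omega(s,m)\geq0$ be the supremum of $|\beta(y)-\beta(y')|$ over $y,y'\in T_s$ such that $\min(y_j,m)=\min(y'_j,m)$ for all $j$. By uniform continuity, $\omega(s,m)$ decreases to $0$ as $m\to\infty$. Being semilinear, it vanishes for large $m$. The infimum of these $m$ is a $\Lambda$-semilinear function of $s$. By \eqref{eq:growth}, there is an integer $M\geq1$ such that $\omega(s,Ms)=0$ whenever $s>0$. The value $s=0$ occurs only if $\Lambda=0$. In that case $\beta$ is homogeneous and bounded on the cone $T_0$, so it vanishes there. Define
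\[
z\colon T\to\RR^\ell,\qquad z_j(y)=\min\bigl(y_j,M\theta(y)\bigr).
\]
Since $\theta\circ z=\theta$, the map $z$ is proper and $\beta=\bar\beta\circ z$. Here $\bar\beta$ is a continuous $\Lambda$-semilinear function on the closed set $Z=z(T)$. As functions on $U^\an$, both $-\theta$ and $\min(v(f_j)-M\theta,0)$ belong to $\cP(U)$. So each $z_j$ belongs to $\cD(U)$.

Next we show that $\bar\beta$ is Lipschitz. Its graph is a finite union of closed convex $\Lambda$-semilinear polyhedra $G_i$. Hence
\[
\bigl\{\bigl(\|z-z'\|,\ |\bar\beta(z)-\bar\beta(z')|\bigr): z,z'\in Z\bigr\}
\]
is a finite union of closed convex polyhedra in the first quadrant, and it meets the vertical axis only at the origin. None of these polyhedra has a vertical recession direction: if $\Lambda\neq0$ the second coordinate is bounded, and if $\Lambda=0$ they are cones. Their finitely many vertices and extreme directions therefore lie below a line through the origin of some finite slope $C$, which we take to be an integer.

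It follows that on $Z$
\[
\bar\beta=\min_i\beta_i,\qquad\text{where}\quad\beta_i(z)=\inf\{u+C\|z-z'\|:(z',u)\in G_i\}.
\]
Each $\beta_i$ is a real-valued convex $\Lambda$-semilinear function on $\RR^\ell$, hence a maximum of finitely many $\Lambda$-affine functions. So $b\in\cD(U)$.
\end{proof}

\begin{proposition}\label{prop:stratum}
Let $U$ be an affine variety and let $\psi\colon U^\an\to\RR^r$ be proper, continuous and definable. If $\Lambda=0$, assume that $\psi^{-1}(0)$ is contractible. Then there is a finite tuple $b$ from $\cD(U)$ such that $(\psi,b)^{-1}(P)\to P$ is a homotopy equivalence for every compact semilinear $P\subseteq(\psi,b)(U^\an)$. In particular, the fibres of $(\psi,b)$ over its image are contractible.
\end{proposition}

\begin{proof}
Apply Fact~\ref{fact:HL} with $\xi=\psi$. The map $(\psi,\eta)$ is proper, so its image $\Sigma\subseteq\RR^r\times[0,\infty]^w$ is closed. It is a homotopy equivalence over every subset of $\Sigma$. Take $\beta$ from Proposition~\ref{prop:collapse} and put $b=\beta\circ(\psi,\eta)$. The coordinates of $b$ lie in $\cD(U)$ by Lemma~\ref{lem:dc}. All nonempty fibres of $(t,\beta)$ on $\Sigma$ are contractible: the only one not covered by Proposition~\ref{prop:collapse}(1) is $\Sigma\cap\{t=0\}$ when $\Lambda=0$, and it is homotopy equivalent to $\psi^{-1}(0)$. Now apply Lemma~\ref{lem:fibrewise}.
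\end{proof}

\section{The Berkovich analytification}\label{sec:berkovich}

Let $X\subseteq\PP^n_K$ be a closed subvariety, with homogeneous coordinates $\mathbf x=(x_0,\dots,x_n)$. For a form $g$ of degree $d$, we write $v(g)$ for the continuous definable function
\[
v(g(\tilde x))-d\min_iv(\tilde x_i)
\]
on $X^\an$, where $\tilde x$ is any tuple of homogeneous coordinates of the point. We put $\trop_\cF=(v(g))_{g\in\cF}$ for a finite sequence $\cF$ of forms. If these forms have a common degree $D\geq1$ and include all monomials of degree $D$, they define a closed embedding of $X$ in a projective space. The image of $\trop_\cF$ is then the tropicalization of this embedding, normalized so that the least monomial coordinate is $0$.

A \emph{Fubini--Study function} is a function $\frac1d\min_{g\in E}v(g)$, where $E$ is a nonempty finite set of forms of degree $d\geq1$. The name comes from non-archimedean pluripotential theory \cite{BE}, but we allow the forms to have common zeros. We prove the theorem first for tuples of such functions.

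\subsection{Fubini--Study coordinates}

By noetherian induction, choose forms $f_1,\dots,f_s$ of a common degree $d_0\geq1$ such that the affine varieties
\[
U_a=X\cap\{f_1=\dots=f_{a-1}=0,\ f_a\neq0\}\qquad(1\leq a\leq s)
\]
partition $X$ and have the following properties. Each $U_a$ is irreducible, its reduced base change to the perfect closure of $K$ is smooth, and each $x_i$ vanishes everywhere or nowhere on it.

We say that a Fubini--Study function has \emph{level $a$} if it is finite on $U_j^\an$ for $j\leq a$ and identically $\infty$ on $U_j^\an$ for $j>a$. An example is $\chi_a=\frac1{d_0}\min_{j\leq a}v(f_j)$. Put
\[
\tau=\bigl(v(x_0),\dots,v(x_n),\chi_1,\dots,\chi_s\bigr).
\]
Each fibre of $\tau$ is compact and lies in a single $U_a^\an$.

\begin{definition}
A continuous definable map $\Psi$ on $X^\an$ is \emph{adequate} if $\tau$ is constant on the fibres of $\Psi$, and $Y\to\Psi(Y)$ is a homotopy equivalence for every fibre $Y$ of $\tau$.
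\end{definition}

Since $X^\an$ is compact, adequacy depends only on the partition of $X^\an$ into the fibres of $\Psi$.

\begin{proposition}\label{prop:FS}
There is an adequate finite tuple of Fubini--Study functions containing $\tau$.
\end{proposition}

\begin{proof}
We construct tuples $\Phi_a$ of functions of level $a$, by descending induction on $a$. Each coordinate of $(\tau,\Phi_{a+1},\dots,\Phi_s)$ is finite on $U_a^\an$ or identically $\infty$ there. Let $\psi\colon U_a^\an\to\RR^r$ list the finite ones. This map is proper, because one of its coordinates is $\chi_a=v(f_a)/d_0$.

Suppose that $\Lambda=0$. Then $\{v(f_a)=0\}\cap U_a^\an$ is the space $U_a^\beth$ of points with a centre on $U_a$. A Fubini--Study function that is finite on $U_a^\an$ vanishes at such a point, since one of its forms is nonzero at the centre. So $\psi^{-1}(0)=U_a^\beth$. For a smooth irreducible variety over a perfect field, this space deformation retracts onto its generic point \cite[Th\'eor\`eme~3.26]{Thuillier}. Purely inseparable base change and reduction do not change the space, so $\psi^{-1}(0)$ is contractible.

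In all cases, Proposition~\ref{prop:stratum} now gives $b=(b_1,\dots,b_m)$ from $\cD(U_a)$. Since $\cP(U_a)$ is closed under sums, we can write $b_i=p_i-p_0$ with $p_0,\dots,p_m\in\cP(U_a)$. For suitable common integers $N,e\geq1$ we have $Np_i=\min_{g\in E_i}v(g/f_a^e)$, where $E_i$ is a finite set of forms of degree $ed_0$ without common zero on $U_a$. Let $\Phi_a=(\phi_0,\dots,\phi_m)$, where
\[
\phi_i=\frac1{(e+1)d_0}\min\Bigl(\min_{g\in E_i}v(f_ag),\ \min_{j<a}v(f_j^{e+1})\Bigr).
\]
These are Fubini--Study functions of level $a$. On $U_a^\an$ we have $(e+1)d_0\phi_i=Np_i+(e+1)v(f_a)$, and therefore
\begin{equation}\label{eq:difference}
\phi_i-\phi_0=\frac N{(e+1)d_0}\,b_i .
\end{equation}

We claim that $\Phi=(\tau,\Phi_1,\dots,\Phi_s)$ is adequate. Let $Y\subseteq U_a^\an$ be a fibre of $\tau$, and keep the notation of step $a$. The functions of level less than $a$ are identically $\infty$ on $Y$. By \eqref{eq:difference}, the finite coordinates of $\Phi|_Y$ differ from $(\psi,b,\phi_0)$ by an invertible linear map. Now $Y$ is the preimage under $(\psi,b)$ of a compact semilinear set, so $Y\to(\psi,b)(Y)$ is a homotopy equivalence with connected fibres. The single remaining function $\phi_0$ maps each of these fibres onto an interval, and Lemma~\ref{lem:one-more} applies.
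\end{proof}

\subsection{From minima to forms}

\begin{lemma}\label{lem:avoid}
Let $\Psi$ be a continuous definable map on $X^\an$ that has the Fubini--Study function $\phi=\frac1d\min(v(e_0),\dots,v(e_q))$ among its coordinates. There is a finite set $N$ of points of the scheme $\PP^q_k$ with the following property. If $G\in\cO[T_0,\dots,T_q]$ is a form of positive degree whose reduction $\overline G$ vanishes at no point of $N$, then $v(G(e_0,\dots,e_q))$ maps each fibre of $\Psi$ onto an interval.
\end{lemma}

\begin{proof}
Where $\phi(x)<\infty$, let $\mathrm{red}(x)$ be the reduction of the point $[e_0(x):\dots:e_q(x)]$. Put $g=G(e_0,\dots,e_q)$. Then
\begin{equation}\label{eq:bound}
v(g)\geq(\deg g)\,\phi ,
\end{equation}
with equality at $x$ if $\phi(x)=\infty$ or $\overline G(\mathrm{red}(x))\neq0$.

Apply Fact~\ref{fact:HL} with $\xi=\Psi$, and take $L$ as in Fact~\ref{fact:acvf}. By orthogonality, the set
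\[
\{(\eta(x),\mathrm{red}(x)): x\in X(L),\ \phi(x)<\infty\}\subseteq[0,\infty]^w\times\PP^q(k_L)
\]
is a finite union of nonempty products. Choose one point in the second factor of each product, and let $N$ consist of their images in $\PP^q_k$. Every fibre of $\eta$ on which $\phi$ is finite contains a point of $X(L)$, hence one whose reduction lies over $N$.

If $\overline G$ vanishes at no point of $N$, equality in \eqref{eq:bound} is thus attained on every fibre of $\eta$. A fibre of $\Psi$ is a union of fibres of $\eta$, which are connected, and $\phi$ is constant on it. Its image under $v(g)$ is therefore a union of intervals with a common left endpoint.
\end{proof}

\begin{proposition}\label{prop:forms}
There are $D\geq1$ and a finite sequence $\cF$ of forms of degree $D$, containing all monomials of degree $D$, such that $\trop_\cF$ is adequate.
\end{proposition}

\begin{proof}
Let $\Psi$ be adequate, with a coordinate $\phi$ as in Lemma~\ref{lem:avoid}. We choose forms $G_0,\dots,G_q$ over $\cO$ successively, and put $g_j=G_j(e_0,\dots,e_q)$. At step $j$, apply Lemma~\ref{lem:avoid} to $(\Psi,v(g_0),\dots,v(g_{j-1}))$. By homogeneous prime avoidance, which holds over any field, there is a form $\overline G_j$ of positive degree over $k$ that vanishes neither at a point of the resulting finite set nor at a generic point of $\{\overline G_0=\dots=\overline G_{j-1}=0\}$. Lift it to $G_j$.

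By Lemma~\ref{lem:one-more}, each step preserves adequacy. The forms $\overline G_0,\dots,\overline G_q$ have no common zero in $\PP^q_k$, since each one lowers the dimension of the common zero set. So \eqref{eq:bound} gives
\[
\phi=\min_j\frac{v(g_j)}{\deg g_j}.
\]

Start from the tuple $\Phi$ of Proposition~\ref{prop:FS}, and do this for each of its coordinates in turn. We obtain finitely many forms $g$ such that $(\Phi,(v(g))_g)$ is adequate and $\Phi$ is determined by the $v(g)$. Let $\cF$ consist of powers of these forms having a common degree $D$, together with all monomials of degree $D$. The valuations of the monomials are determined by $\tau$. Hence $\trop_\cF$ has the same fibres as $(\Phi,(v(g))_g)$.
\end{proof}

\subsection{The homotopy equivalence theorem}

\begin{theorem}\label{thm:main}
Let $K$ be a complete non-archimedean field, possibly trivially valued, and let $X\subseteq\PP^n_K$ be a closed subvariety. There are $D\geq1$ and a finite sequence $\cF$ of forms of degree $D$, containing all monomials of degree $D$, such that
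\[
\trop_\cF\colon Y\longrightarrow\trop_\cF(Y)
\]
is a homotopy equivalence for $Y=X^\an$, and more generally for $Y=\trop_{\mathbf x}^{-1}(P)$ with $P\subseteq\RR_\infty^{n+1}$ any semilinear set.
\end{theorem}

\begin{proof}
Take $\cF$ from Proposition~\ref{prop:forms}, and apply Fact~\ref{fact:HL} with $\xi=\trop_\cF$. We obtain continuous surjections
\[
X^\an\xrightarrow{\ \eta\ }\Sigma\xrightarrow{\ f\ }\trop_\cF(X^\an)\longrightarrow\tau(X^\an),
\]
of which the last two are semilinear maps of compact sets. The map $\eta$ is a homotopy equivalence over every subset of $\Sigma$. So adequacy says that $f$ is a homotopy equivalence over each point of $\tau(X^\an)$. By Lemma~\ref{lem:fibrewise} it is one over each semilinear subset of $\tau(X^\an)$, and then so is $f\eta=\trop_\cF$. Since $\tau$ contains $\trop_{\mathbf x}$, this covers every set $Y$ in the statement.
\end{proof}

\begin{corollary}\label{cor:affine}
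Let $X$ be an affine variety over $K$, let $\cF_0$ be a finite sequence in $K[X]$, and let $Y_1,\dots,Y_r\subseteq X^\an$ be definable. There is a finite sequence $\cF\supseteq\cF_0$ of generators of $K[X]$ such that each of $X^\an,Y_1,\dots,Y_r$ is a union of fibres of $\trop_\cF$ and maps to its image by a homotopy equivalence. In particular, the inverse system of tropicalizations of $X$ has a cofinal subsystem in which all transition maps, and all projections from $X^\an$, are homotopy equivalences.
\end{corollary}

\begin{proof}
Enlarge $\cF_0$ so that it generates $K[X]$ and each $Y_i$ is the preimage of a semilinear set under $\trop_{\cF_0}$. Embed $X$ in $\Aa^n=\{x_0\neq0\}\subseteq\PP^n$ by $\cF_0$, and apply Theorem~\ref{thm:main} to its closure. Let $\cF'$ be the resulting sequence of forms. The sets $X^\an$ and $Y_i$ are preimages of semilinear sets under $\trop_{\mathbf x}$, so the theorem applies to them. The sequence $\cF=(g/x_0^D)_{g\in\cF'}$ contains $\cF_0$. On $X^\an$ we have
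\[
v(g/x_0^D)=v(g)-v(x_0^D),\qquad v(x_0)=-\min\bigl(0,\min_{f\in\cF_0}v(f)\bigr).
\]
So $\trop_\cF$ and $\trop_{\cF'}$ differ there by a homeomorphism of their images. For the last assertion, a transition map between two such tropicalizations commutes with the homotopy equivalences from $X^\an$.
\end{proof}

\begin{corollary}\label{cor:qp}
Every quasi-projective variety $X$ over $K$ has a closed embedding in a torus-invariant open subset of a projective space for which the map from $X^\an$ to the tropicalization is a homotopy equivalence. The same embedding can be made to work for finitely many given definable subsets.
\end{corollary}

\begin{proof}
Take a projective closure $\overline X$. The given definable sets are described by the valuations of finitely many forms, and $\overline X\setminus X$ is cut out by finitely many more. Re-embed $\overline X$ by powers of all these forms having a common degree, together with all monomials of that degree, and apply Theorem~\ref{thm:main}. In the resulting embedding $\overline X\setminus X$ is still cut out by coordinates.
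\end{proof}

\begin{corollary}\label{cor:skeleton}
Let $X$ be affine, and let $\sigma(\Sigma)\subseteq X^\an$ be a skeleton as in Fact~\ref{fact:HL}. For a cofinal set of sequences $\cF$, the map $\trop_\cF$ sends $\sigma(\Sigma)$ homeomorphically onto a deformation retract of $\trop_\cF(X^\an)$.
\end{corollary}

\begin{proof}
In Corollary~\ref{cor:affine}, take $\cF_0$ so large that $\eta$ factors through $\trop_{\cF_0}$. Then $\eta=\bar\eta\circ\trop_\cF$, and $\bar\eta$ is continuous because $\trop_\cF$ is proper. The homotopy equivalence $i=\trop_\cF\circ\sigma$ satisfies $\bar\eta i=\id$. So $i$ is an embedding, and the retraction $i\bar\eta$ is homotopic to the identity.
\end{proof}

\section{The real analytification}\label{sec:real}

In this section $K$ is real closed, with a nontrivial convex valuation $v\colon K\to\RR_\infty$. It need not be complete. We call $K$ \emph{separable} if it has a countable dense subset. We identify the real tropical hyperfield with $\RR$ through the nondecreasing map $\rho(a)=\operatorname{sgn}(a)e^{-v(a)}$. Then $\trop_\cF=(\rho(f))_{f\in\cF}$ is a continuous map from the real analytification $X_r^\an$ to $\RR^\cF$, and it is proper if $\cF$ generates $K[X]$ \cite[Lemma~3.7]{JSY}. For $K=\Lau{\RR}$, the space $X_r^\an$ is both $X(H)$ and $\widehat X_T(K)$ in the notation of \cite[Proposition~4.6 and Corollary~5.17]{CVY}.

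Fix a real closed valued extension $L$ of $K$ with value group $\RR$. Real closed valued fields eliminate quantifiers down to signs and valuations of polynomials; see \cite[Proposition~5.2]{CVY}. So for a definable set $Y$, the image $\trop_\cF(Y_r^\an)$ is semi-algebraic and equals $\trop_\cF(Y(L))$. For large $\cF$, the set $Y_r^\an$ is the preimage of its image.

\subsection{Cylindrical families}

We adapt Thom's lemma and the stratifying families of real algebraic geometry \cite[Sections~2.5 and~9.1]{BCR}, with $\rho$ in place of the sign.

\begin{lemma}\label{lem:thom}
Let $\cH\subseteq L[y]$ be a finite set that contains $y$ and the derivative of each of its nonconstant members. Then $\gamma=\trop_\cH\colon L\to\RR^\cH$ has convex fibres, and it maps nonempty convex sets to contractible sets.
\end{lemma}

\begin{proof}
Impose the conditions $\rho(h)=u_h$ in order of increasing degree. On the convex set cut out by the earlier conditions, $h'$ has constant sign. So $\rho\circ h$ is monotone there, and its level sets are convex. This proves the first assertion.

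Divide $L$ into finitely many closed intervals $J$ on which every $h\in\cH$ is monotone. On each $J$ put $s=c_J+\sum_h\pm\rho(h)$, with signs that make every term nondecreasing and constants $c_J$ that make the definitions agree at common endpoints. Then $s$ induces an isometry from $\gamma(J)$, with the $\ell^1$-metric, onto $s(J)\subseteq\RR$. The set $\gamma(J)$ is closed, being the image of $J_r^\an$ under a proper map. Hence $s(J)$ is closed. If $s(y)<s(y')$ with $y,y'\in J$, then some $\rho(h)$ differs at $y$ and $y'$. It takes a strictly intermediate value between them, by the intermediate value theorem in $L$ and the surjectivity of $\rho$, and then so does $s$. Therefore $s(J)$ is an interval.

Since the fibres of $\gamma$ are convex, $\gamma(y)=\gamma(y')$ is equivalent to $s(y)=s(y')$ on all of $L$. So $s$ induces a homeomorphism from $\gamma(L)$ onto the interval $s(L)$. As $s$ is nondecreasing, it maps convex sets onto intervals.
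\end{proof}

\begin{definition}
Let $\cF\subseteq K[x_1,\dots,x_n]$ be a finite set containing the variables. Put $\cF_i=\cF\cap K[x_1,\dots,x_i]$ and $T_\cF=\trop_\cF(L^n)$. We call $\cF$ \emph{cylindrical} if, for $1\leq i\leq n$:
\begin{enumerate}[(a)]
\item $\partial f/\partial x_i\in\cF$ for every $f\in\cF_i\setminus\cF_{i-1}$;
\item for $a\in L^{i-1}$, the set $\trop_{\cF_i}(\{a\}\times L)$ depends only on $\trop_{\cF_{i-1}}(a)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:cylindrical}
Every finite set of polynomials is contained in a cylindrical one. If $\cF\subseteq\cG$ are cylindrical, then $T_\cG\to T_\cF$ is a proper surjection with contractible fibres.
\end{proposition}

\begin{proof}
For $i=n,\dots,1$, first add derivatives to ensure (a). By quantifier elimination, the set of values of $\trop_{\cF_i\setminus\cF_{i-1}}$ on $\{a\}\times L$ depends only on the signs and valuations of finitely many polynomials in $a$ over $K$. Adding these ensures (b). Later additions lie in $K[x_1,\dots,x_{i-1}]$ and preserve both conditions at level $i$.

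The map $T_\cG\to T_\cF$ is proper and surjective because $\trop_\cF$ is proper onto $T_\cF$. Fix $u\in T_\cF$, let $u_i$ be its $\cF_i$-part, and let $B_i\subseteq\trop_{\cG_i}(L^i)$ be the fibre over $u_i$. The sets $B_i$ are compact and semi-algebraic, and $B_0$ is a point. By (b) for $\cG$, the fibre of $B_i\to B_{i-1}$ over a point $\trop_{\cG_{i-1}}(a)$ is
\[
\trop_{\cG_i}(\{a\}\times J),\qquad J=\{y\in L:\trop_{\cF_i}(a,y)=u_i\}.
\]
The set $J$ is nonempty by (b) for $\cF$. By Lemma~\ref{lem:thom}, it is convex and the displayed fibre is contractible. So $B_i\to B_{i-1}$ is a homotopy equivalence by Lemma~\ref{lem:fibrewise}, and $B_n$ is contractible.
\end{proof}

\subsection{Shape and homotopy type}

We use Haver's theorem \cite{Haver}. Let $f\colon A\to B$ be a proper surjection of separable metrizable absolute neighbourhood retracts (ANRs) with contractible fibres. Then for every open cover of $B$ there are $g\colon B\to A$ and homotopies $fg\simeq\id$ and $gf\simeq\id$ whose tracks, viewed in $B$, lie in members of the cover.

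\begin{lemma}\label{lem:limit}
Let $f_m\colon P_{m+1}\to P_m$, for $m\geq0$, be proper surjections of real semi-algebraic sets with contractible fibres. Then the projection from $P_\infty=\varprojlim P_m$ to $P_0$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
Write $p_j\colon P_\infty\to P_j$ and $f_{jm}\colon P_m\to P_j$ for the projections. Each $P_m$ is an ANR and a $G_\delta$ subset of a Euclidean space. Choose complete metrics for which every $f_m$ is $1$-Lipschitz. Let $g_m$ be given by Haver's theorem, with tracks of diameter at most $2^{-m}$ in $P_m$.

Fix $i$ and $j$. The maps $f_{jm}g_{m-1}\cdots g_i\colon P_i\to P_j$ with indices $m$ and $m+1$ are joined by a homotopy with tracks of diameter at most $2^{-m}$. They therefore converge uniformly to the $j$th component of a continuous map $s_i\colon P_i\to P_\infty$. We have $s_i=s_{i+1}g_i$, and $p_js_i$ is within $2^{1-i}$ of $f_{ji}$ for $j\leq i$. Concatenating the homotopies for $i=j=0$ gives $\id\simeq p_0s_0$.

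Next, $s_ip_i=s_{i+1}(g_if_i)p_{i+1}$ is homotopic to $s_{i+1}p_{i+1}$ through maps whose $j$th component is within $2^{1-i}$ of $p_j$ for all $j\leq i$. The concatenation of these homotopies extends continuously by the identity, so $s_0p_0\simeq\id$.
\end{proof}

A map $Y\to P$ is a \emph{shape equivalence} if it induces a bijection $[P,Z]\to[Y,Z]$ on homotopy classes for every metrizable ANR $Z$. For paracompact spaces, such a map induces an isomorphism on \v Cech cohomology with constant coefficients.

\begin{theorem}\label{thm:real}
Let $X$ be an affine variety over $K$. Every finite sequence in $K[X]$ extends to a finite sequence $\cF$ of generators with the following property. For every semi-algebraic $P\subseteq\trop_\cF(X_r^\an)$, the map $\trop_\cF^{-1}(P)\to P$ is a shape equivalence. If $K$ is separable, it is a homotopy equivalence.
\end{theorem}

\begin{proof}
Embed $X$ in $\Aa^n$. Let $\cF$ be a cylindrical set containing equations for $X$ and lifts of the given functions. Then $Y=\trop_\cF^{-1}(P)$ is the same whether it is computed in $X_r^\an$ or in $\Aa^{n,\an}_r$. It is $\sigma$-compact, since $\trop_\cF$ is proper.

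Any countable set of polynomials lies in the union of a chain $\cF=\cG^0\subseteq\cG^1\subseteq\cdots$ of cylindrical sets. Let $P_m\subseteq T_{\cG^m}$ be the preimage of $P$. By Proposition~\ref{prop:cylindrical} and Lemma~\ref{lem:limit}, the map $P_\infty\to P$ is a homotopy equivalence. The map $q\colon Y\to P_\infty$ is proper, and it is surjective by compactness of the fibres of $\trop_\cF$. So $q$ and $q\times\id_{[0,1]}$ are quotient maps.

If $K$ is separable, take a chain that contains all polynomials over a countable dense subfield. At each point of $Y$, the value $\rho(f)$ depends continuously on the coefficients of $f$. So these polynomials separate points, and $q$ is a homeomorphism.

In general, let $h\colon Y\to Z$ be continuous with $Z$ metrizable. The set $\{(x,x'):h(x)\neq h(x')\}$ is $\sigma$-compact. It is covered by the open sets $\{\rho(f(x))\neq\rho(f(x'))\}$, hence by countably many of them. So $h$ factors continuously through $q$ for some chain. The same argument applies to a homotopy $Y\times[0,1]\to Z$. Since each $P_\infty\to P$ is a homotopy equivalence, $[P,Z]\to[Y,Z]$ is surjective and injective.
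\end{proof}

\subsection{The homeomorphism type over a separable field}

For a semi-algebraic set $S$, the space $S_r^\an$ is the subspace of the real spectrum $\widetilde S$ of points whose residue field is relatively archimedean over $K$ \cite[Theorem~3.17]{JSY}. It is therefore functorial for continuous semi-algebraic maps. It is compact if $S$ is closed and bounded, and connected if $S$ is an interval \cite[Section~4]{JSY}. For countable fields and closed bounded sets, the next result is closely related to Astier's back-and-forth equivalence between lattices of definable sets \cite{Astier}. We give a direct proof.

\begin{theorem}\label{thm:polyhedron}
Suppose that $K$ is separable. Let $S\subseteq K^n$ be semi-algebraic, and triangulate it as a union of open simplices of a finite simplicial complex $\Delta$ over $K$. Then $S_r^\an$ is homeomorphic to the corresponding union of open simplices in the real realization of $\Delta$. In particular, $\Aa^{n,\an}_r$ is homeomorphic to $\RR^n$.
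\end{theorem}

\begin{proof}
Let $Q_d$ be the real analytification of the cube $[0,1]^d\subseteq K^d$. It is compact, and it is metrizable because countably many functions separate its points. We claim that $Q_d$ is homeomorphic over $Q_{d-1}$ to $Q_{d-1}\times[0,1]$, with the faces $x_d=0$ and $x_d=1$ going to the two ends.

The fibre over $p\in Q_{d-1}$ is the real analytification of the unit interval over the real closure $L_p$ of the residue field of $p$ \cite[Lemma~3.21]{JSY}. It is connected. Its points are elements or cuts of $L_p$, so it is linearly ordered. Given $q<q'$ in this fibre, choose $\alpha\in L_p$ with $q\leq\alpha\leq q'$. The element $\alpha$ is the value at $p$ of a continuous semi-algebraic function on a cell containing $p$. Since $p$ is relatively archimedean, it lies in a closed bounded semi-algebraic subset of this cell. The semi-algebraic Tietze theorem \cite[Proposition~2.6.9]{BCR} gives a continuous semi-algebraic $g$ on $[0,1]^{d-1}$ with $g(p)=\alpha$. The function $\rho(x_d-g)$ is continuous on $Q_d$ and nondecreasing on every fibre, and it is smaller at $q$ than at $q'$.

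The pairs $q<q'$ in a common fibre form a second countable space. So countably many such functions $h_j$ separate all these pairs. The sum $h=\sum_j2^{-j}\arctan h_j$ is continuous and strictly increasing on every fibre. Rescale it affinely on each fibre so that it equals $0$ on the face $x_d=0$ and $1$ on the face $x_d=1$. As the fibres are connected, we obtain a continuous bijection $Q_d\to Q_{d-1}\times[0,1]$. This proves the claim.

By induction, $Q_d$ is a closed $d$-ball whose boundary is the analytification of the boundary of the cube. The same then holds for a closed $d$-simplex. So the analytification of $\Delta$ is a finite regular cell complex with the face poset of $\Delta$. Extending cell by cell by coning gives a homeomorphism to the real realization that respects open simplices.
\end{proof}

\begin{remark}\label{rmk:paths}
It is asserted in \cite[Theorem~3.20]{JSY} that every path in $X_r^\an$ is constant. Theorem~\ref{thm:polyhedron} shows that this fails over separable fields, already for the affine line. The argument given there begins by shrinking a nonconstant path so that it avoids $X(K)$, which is not always possible.

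For $K=\Lau{\RR}$ the obstruction is real. A path from $0$ to $1$ in $\Aa^{1,\an}_r$ would pass through every real number $c\in(0,1)$, since $\rho(x-c)$ changes sign. It would thus meet uncountably many disjoint open sets $\{v(x-c)>0\}$, which is impossible. Every tropicalization of the line is path connected, so shape equivalence cannot be improved to homotopy equivalence in Theorem~\ref{thm:real} for this field.
\end{remark}

\section{The remaining residue fields}\label{sec:other}

Let $K$ be a nontrivially valued \emph{bm-field} in the sense of \cite[Definition~5.1]{CVY}, with theory $T$. Thus $K$ is henselian of equicharacteristic $0$, each group $K^\times/(K^\times)^n$ is finite, and the residue field $k$ eliminates quantifiers in the ring language with constants and predicates $P_n$ for the $n$th powers.

For an affine variety $X$, the points of $\widehat X_T(K)$ are types over $K$. We need two facts from \cite[Section~5.2]{CVY}. A point is determined by the valuations and the power classes of the functions $f\in K[X]$, and these valuations lie in $v(K)$. Moreover, the class of $f$ modulo $n$th powers is locally constant where $f\neq0$.

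The theorem below is observed for the residue field $\CC(\!(x)\!)$ in \cite[Section~5.5]{CVY}. A similar dichotomy for the \'etale-open topology is proved in \cite{JTWY}.

\begin{lemma}\label{lem:norms}
If $k$ is neither algebraically closed nor real closed, there are $n\geq2$ and monic polynomials $\bar g,\bar h\in k[z]$ of the same degree, without roots in $k$, such that $\bar g(0)/\bar h(0)\notin P_n$.
\end{lemma}

\begin{proof}
Suppose that there are none, and let $l/k$ be a proper finite extension. Every element of $l^\times$ is a quotient $\alpha/\beta$ with $\alpha,\beta\in l\setminus k$. Taking $\bar g=N_{l/k}(z+\alpha)$ and $\bar h=N_{l/k}(z+\beta)$, we see that every norm from $l$ lies in every $P_n$.

If $p$ is prime and $c\notin P_p$, then $z^p-c$ is irreducible and its root has norm $(-1)^{p-1}c$. So $p=2$ and $-c$ is a square. There are now two cases.

If every element is a square, all the predicates $P_n$ are trivial. Quantifier elimination makes $k$ strongly minimal, hence algebraically closed \cite{Macintyre}.

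Otherwise $-1$ is not a square, and every element is a square up to sign. Sums of two squares are norms from $k(\sqrt{-1})$, so they are squares. Thus the squares define an ordering of $k$, and each $P_n$ is $k$ or $k_{\geq0}$. By quantifier elimination, definable subsets of $k$ are finite unions of convex sets. An ordered field with this property is real closed \cite[Theorem~5.3]{MMS}.
\end{proof}

\begin{theorem}\label{thm:other}
If $k$ is neither algebraically closed nor real closed, then any two points of $\widehat X_T(K)$ are separated by a clopen set. In particular, the $p$-adic analytifications of \cite{CVY} are totally disconnected.
\end{theorem}

\begin{proof}
Lift the polynomials of Lemma~\ref{lem:norms} to monic polynomials $g,h$ over the valuation ring. They have no roots in any elementary extension of $K$. So for $f\in K[X]$ the set
\[
D_f=\{p\in\widehat X_T(K): p\text{ contains the formula }P_n(g(f)/h(f))\}
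\]
is clopen. Where $v(f)<0$, the quotient $g(f)/h(f)$ has residue $1$ and is an $n$th power by henselianity. Where $v(f)>0$, it has residue $\bar g(0)/\bar h(0)$ and is not an $n$th power. Hence
\[
\{v(f)<0\}\subseteq D_f\subseteq\{v(f)\leq0\}.
\]

Let $p\neq q$. Suppose first that some $f$ has different valuations at the two points, say $v(f(p))<v(f(q))$. Choose $c\in K^\times$ with $2v(f(p))<v(c)<2v(f(q))$. Then $D_{f^2/c}$ contains $p$ and not $q$.

Otherwise some $f$ has the same finite valuation at $p$ and $q$, but different classes modulo $m$th powers for some $m$. Scale $f$ so that this valuation is negative. Both points then lie in the clopen set $D_f$, on which $f$ does not vanish. The class of $f$ modulo $m$th powers partitions $D_f$ into clopen sets that separate them.
\end{proof}

\end{document}
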